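\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{predl}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\oo}{\mathfrak o}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\renewcommand{\k}{\mathsf k}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ktop}{K^{\mathrm{top}}}
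\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Rdim}{Rdim}
\DeclareMathOperator{\Ddim}{Ddim}

\title[Regularity, smoothness and the lattice conjecture]{A regular dg algebra that is not smooth, and a counterexample to the lattice conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct, over every field of characteristic two, a compact dg algebra of finite Rouquier dimension and infinite diagonal dimension. It is the crossed product of an abelian variety by a Fourier--Mukai involution. Lifting the construction to characteristic zero, we disprove the lattice conjecture for the topological $K$-theory of smooth and compact dg algebras.
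\end{abstract}

\maketitle

\section{Introduction}

There are two ways of saying that a compact dg algebra $A$ is nonsingular. It is \emph{regular} if the Rouquier dimension $\Rdim\Perf(A)$ is finite, and \emph{smooth} if the diagonal dimension $\Ddim\Perf(A)$ is finite. Elagin and Lunts \cite{EL} compare these dimensions. They prove that $\Rdim\le\Ddim$, and point out that an inseparable field extension is regular but not smooth.

We address the following two problems.

\begin{enumerate}
\item Over a perfect field, is every regular compact dg algebra smooth?
\item Let $B$ be a smooth and compact dg algebra over $\C$. Is the Chern character $\Ktop_*(B)\otimes\C\to HP_*(B)$ an isomorphism?
\end{enumerate}

1) The answer is positive for projective schemes \cite{Or16} and for finite-dimensional dg algebras \cite{Or20}, hence for connective ones \cite{RS}. To our knowledge the general case was open. We show that the answer is negative.

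\begin{theorem}[see Theorem \ref{theorem_main}]
\label{theorem_A}
There is a compact dg algebra $A$ over $\F_2$ such that for every field $\k$ of characteristic $2$
$$\Rdim\Perf(A_\k)\le 44,\qquad \Ddim\Perf(A_\k)=\infty.$$
\end{theorem}

It follows that, over an algebraically closed field, a tensor product of two compact dg algebras of finite Rouquier dimension can have infinite Rouquier dimension (Corollary~\ref{cor_tensor}).

2) A positive answer is the \emph{lattice conjecture} of Blanc \cite{Bl}. It would supply the rational structure in the noncommutative Hodge theory of Katzarkov, Kontsevich and Pantev \cite{KKP}. It is known for schemes and finite-dimensional algebras \cite{Bl}, for many quotient stacks \cite{HLP}, and for connective compact dg algebras \cite{Ko}. We show that it is false.

\begin{theorem}[=Theorem \ref{theorem_lattice}]
\label{theorem_B}
There are a complex abelian variety $H$ of dimension $8$ and an action of $\Z/2$ on $\Perf(H)$ with the following property. The equivariant category is $\Perf(B)$ for a smooth and compact dg algebra $B$, and the map $\Ktop_*(B)\otimes\C\to HP_*(B)$ is not surjective.
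\end{theorem}

In particular, the equivariant category of a finite group action on the derived category of a smooth projective variety need not be of geometric origin (Corollary~\ref{cor_geom}). This answers a question raised in \cite{Pe}.

Both theorems come from one construction. We take a power $H$ of an elliptic curve with complex multiplication, and equip $\Perf(H)$ with a noncommutative convolution. Every endofunctor of $\Perf(H)$ is built from left and right convolutions. The involution is a left convolution, and it does not interact with the right ones. In characteristic $2$, an equivariant object that is not built from induced objects would produce a periodic complex on $H$ that behaves as an operator of rank one for the right convolution. We rule out such complexes using Bridgeland stability. Thus the crossed product has no singular modules, although its diagonal bimodule is singular. In characteristic zero this makes the twisted sector of $HP$ inaccessible to $K$-theory.

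The calculus of convolutions is a version of Polishchuk's Weil representation for abelian varieties \cite{Po02}. The stability conditions are those of Y.~Liu \cite{Liu}. Their uniqueness is due to Li, Macr\`i, Perry, Stellari and Zhao \cite{LMPSZ}, building on \cite{FLZ}. We include a proof of the uniqueness because we need it in characteristic $2$.

The text is organized as follows. Section \ref{section_background} fixes notation. In Section \ref{section_involution} we construct the involution. Section \ref{section_stability} deals with stability conditions. Theorem \ref{theorem_A} is proved in Section \ref{section_dimensions} and Theorem \ref{theorem_B} in Section \ref{section_lattice}.

\section{Background material and notation}
\label{section_background}

\subsection{Some notation}
All functors are derived. Our dg categories are pre-triangulated and Karoubian, and dg functors between categories $\Perf(Y)$ are identified with their kernels \cite{To}. As in \cite{EL}, $\langle G\rangle_m$ consists of the direct summands of objects obtained from finite sums of shifts of $G$ using $m$ cones. We write $\delta_x$ for the skyscraper sheaf at a point $x$.

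For a stability condition $(Z,\cP)$ in the sense of \cite{Br}, we denote by $\gr_\phi M\in\cP(\phi)$ the Harder--Narasimhan (HN) factor of $M$ of phase $\phi$.

\subsection{Group actions}
Let $\Gamma=\{1,\gamma\}$ be the group of order two. Actions of $\Gamma$ on dg categories are homotopy coherent, and $\cC^\Gamma$ is the category of homotopy fixed points. The forgetful functor $\Res\colon\cC^\Gamma\to\cC$ has a two-sided adjoint $\Ind$. For $X,Y\in\cC^\Gamma$ we denote by $\RHom(X,Y)$ the complex of morphisms in $\cC$, with its $\Gamma$-action. Morphisms in $\cC^\Gamma$ are given by $H^*(\Gamma,\RHom(X,Y))$.

Suppose $\cC$ has a generator $G$. Replacing $G$ by $\Res\Ind G$, we may assume that it is equivariant. Then $R=\End(G)$ has a model with a strict action of $\Gamma$, and $\cC^\Gamma$ is the category of $R\rtimes\Gamma$-modules that are perfect over $R$. The subcategory $\Perf(R\rtimes\Gamma)\subset\cC^\Gamma$ is the thick subcategory generated by induced objects.

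\begin{lemma}
\label{lemma_actions}
Let $Y,Y'$ be abelian schemes over a field or a discrete valuation ring $\Lambda$.
\begin{enumerate}
\item An autoequivalence $\Phi$ of $\Perf(Y)$ with $\Phi^2\simeq\id$ extends to an action of $\Gamma$ if and only if a class $o(\Phi)\in H^3(\Gamma,\Lambda^\times)$ vanishes. One has $o(\Phi\boxtimes\Phi')=o(\Phi)+o(\Phi')$.
\item If $\Lambda$ is a perfect field of characteristic $2$, then the extension exists and is unique. An equivalence $\Perf(Y)\to\Perf(Y')$ that intertwines two such involutions up to isomorphism has an equivariant structure, unique up to isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Each component of the space of equivalences has $\pi_1=HH^0(Y)^\times=\Lambda^\times$ and no higher homotopy groups \cite{To}. Both parts follow by obstruction theory. In (2) the group $\Lambda^\times$ is uniquely $2$-divisible, so $H^{>0}(\Gamma,\Lambda^\times)=0$.
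\end{proof}

\subsection{Stable categories}
Let $\k$ have characteristic $2$. The generator $t\in H^1(\Gamma,\k)$ acts on $\cC^\Gamma$, and there are triangles
\begin{equation}
\label{eq_t}
X[-1]\xrightarrow{t}X\to\Ind\Res X.
\end{equation}
Denote by $\St(\cC)$ the Karoubian envelope of the quotient of $\cC^\Gamma$ by the induced objects. Since $t$ vanishes on induced objects, passing to this quotient amounts to inverting $t$. Hence $[1]\simeq\id$ on $\St(\cC)$, and morphisms are given by Tate cohomology:
$$\Hom_{\St(\cC)}(X,Y)=\hat H^0(\Gamma,\RHom(X,Y)).$$
Equivariant functors descend to stable categories.

A complex of $\k\Gamma$-modules with finite-dimensional total cohomology is stably isomorphic to a sum of copies of $\k$. Therefore $\hat H^0$ commutes with tensor products of such complexes, and vanishes exactly on the perfect ones.

\section{A Fourier--Mukai involution}
\label{section_involution}

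\subsection{The abelian variety}
Put $\KK=\Q(\sqrt{-7})\subset\C$, $a=(1+\sqrt{-7})/2$ and $\oo=\Z[a]$. Thus $a+\bar a=1$ and $a\bar a=2$. The elliptic curve
$$E\colon\quad y^2+xy=x^3-x^2-2x-1$$
over $\Z_2$ has complex multiplication by $\oo$. Its reduction has two $\F_2$-points. So the reduction is ordinary, and we may normalize the action of $\oo$ so that $a$ reduces to the Frobenius endomorphism. In this section the base ring is a field or a discrete valuation ring over $\Z_2$.

Consider the matrix
$$\omega_4=\sqrt{-7}\cdot I+S,\qquad
S=\begin{pmatrix}0&-1&-1&-2\\ 1&0&-2&1\\ 1&2&0&-1\\ 2&-1&1&0\end{pmatrix},\qquad S^2=-6I.$$
Let $n$ be a positive multiple of $4$, let $\omega\in M_n(\oo)$ be a block sum of copies of $\omega_4$, and put $H=E^n$. Write $\dagger$ for the conjugate transpose. Then
\begin{equation}
\label{eq_omega}
\omega^\dagger=-\omega,\qquad\det\omega=1,\qquad h:=\omega/\sqrt{-7}\ \text{ is positive definite}.
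\end{equation}
Indeed, the eigenvalues of $h$ are $1\pm\sqrt{6/7}$.

For points $x,y\in H(T)$ let $\langle x,y\rangle\in\Pic(T)$ be the tensor product of the pullbacks of the Poincar\'e bundle $\cO(0\times E+E\times0-\Delta)$ along the maps $(x_i,y_i)$. We write $\Pic(T)$ additively. This pairing is symmetric and bi-additive, and $\langle ux,y\rangle=\langle x,u^\dagger y\rangle$ for $u\in M_n(\oo)$. Put
$$b(x,y)=\langle a\omega x,y\rangle.$$
Since $a+\bar a=1$, we have
\begin{equation}
\label{eq_comm}
b(x,y)-b(y,x)=\langle\omega x,y\rangle,\qquad\text{hence}\quad\langle\omega x,x\rangle=0.
\end{equation}
We extend $b$ to $H^m$ by summing over the factors.

\subsection{Convolution}
For $M,N\in\Perf(H^m)$ let $M*N$ be the pushforward of $(M\boxtimes N)\otimes b$ under addition. This product is associative because $b$ is bi-additive, and its unit is $\delta_0$. Define a dg functor
$$W\colon\Perf(H^m\times H^m)\to\End(\Perf(H^m)),\qquad M\boxtimes N\mapsto M*(-)*N.$$
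In the formulas below, $\int_v$ denotes pushforward along the variable $v$.

\begin{lemma}
\label{lemma_W}
The functor $W$ is an equivalence.
\end{lemma}

\begin{proof}
By \eqref{eq_comm}, the kernel of $W(M)$ in the variables $(s,s+u)$ is
$$\int_x M(x,u-x)\otimes\big(\langle\omega x,s\rangle+b(x,u-x)+b(s,u)\big).$$
As $\omega$ is invertible, this is a composition of changes of variables, twists by line bundles and a Fourier--Mukai transform \cite{Mu}.
\end{proof}

Let $r\in\oo^m$ be a column with $r^\dagger r=2$, regarded as a map $H\to H^m$. Put
$$\Pi_r=r_*\big(b(v,v)\big)[n/2]\in\Perf(H^m),\qquad\rho_r(x)=x-rr^\dagger x.$$

\begin{lemma}
\label{lemma_reflection}
One has $\Pi_r*\Pi_r\simeq\delta_0$, and an isomorphism of dg functors $\Pi_r*(-)*\Pi_r\simeq\rho_{r*}$.
\end{lemma}

\begin{proof}
The object $\Pi_r*\Pi_r[-n]$ is the pushforward, along $(v,w)\mapsto r(v+w)$, of the line bundle
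$$b(v,v)+b(w,w)+2b(v,w)=b(u,u)+\langle\omega v,u\rangle,\qquad u=v+w.$$
Since $\int_v\langle\omega v,u\rangle=\delta_0[-n]$, the first claim follows.

For the second claim we check that $\Pi_r*\delta_x\simeq\delta_{\rho_r(x)}*\Pi_r$ for the universal point $x$. Put $d=r^\dagger x$, so that $r^\dagger\rho_r(x)=-d$. Up to the shift, the left side is the pushforward of $b(v,v)+b(v,d)$ along $x+rv$. The right side is the pushforward of $b(w,w)-b(d,w)$ along $x-rd+rw$. The substitution $w=v+d$ identifies them.
\end{proof}

We use two cases of this lemma. For $m=1$ and $r=a$ we get an involution
$$\Phi=\Pi_a*(-)\quad\text{of }\Perf(H),$$
and $\rho_a=-1$. For $m=2$ and $r=(1,-1)^T$ we get an involution
$$\tau=\Pi_r*(-)\quad\text{of }\Perf(H^2),$$
and $\rho_r$ is the swap $s$ of the two factors. The involution $\tau$ commutes with $(-1)_*$, and $(-)*\Pi_r\simeq\tau s$. Lemma \ref{lemma_reflection} gives isomorphisms, functorial in $M$,
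\begin{align}
\Phi\circ W(M)\circ\Phi&\simeq W\big(((-1)\times\id)_*M\big),&&M\in\Perf(H\times H),\label{eq_conj}\\
s\circ W(M)&\simeq W\big((\tau\boxtimes\tau s)M\big),&&M\in\Perf(H^2\times H^2).\label{eq_swap}
\end{align}
The functor $W$ for $H^2$ is the external square of the functor $W$ for $H$.

\subsection{The dg algebra}
By Lemma \ref{lemma_actions}, the involution $\Phi$ extends to an action of $\Gamma$ over $\F_2$. If $n=8$, it extends to an action over $\Z_2$: it is then an external square, and $H^3(\Gamma,\Z_2^\times)$ is killed by $2$.

\begin{definition}
Let $R$ be the endomorphism dg algebra of an equivariant generator of $\Perf(H)$. Put $A=R\rtimes\Gamma$.
\end{definition}

The dg algebra $A$ is compact. It is defined over $\F_2$ for every $n$, and over $\Z_2$ for $n=8$.

\section{Stability conditions}
\label{section_stability}

In this section $\k$ is algebraically closed of characteristic $2$.

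\subsection{Uniqueness}

\begin{definition}
A stability condition $(Z,\cP)$ on $\Perf(E^N)$ is \emph{good} if $Z$ is numerical with values in $\KK$, and $\cP$ is invariant under translations and under twists by $\Pic^0(E^N)$.
\end{definition}

\begin{lemma}[{cf.\ \cite{FLZ,LMPSZ}}]
\label{lemma_unique}
For a good stability condition all skyscraper sheaves are semistable of the same phase. Two good stability conditions with the same central charge and the same phase of skyscrapers coincide.
\end{lemma}

\begin{proof}
Let $D_j$ consist of the complexes whose support has finite image in the product of the last $N-j$ factors. We claim that $M\in D_j$ if and only if $M$ is invariant under twists by $\Pic^0(E^{N-j})$. In one direction, a line bundle is trivial near a finite set. In the other, let $q$ be the projection to one of the last $N-j$ factors and let $G$ be a generator. The cohomology sheaves of $q_*(M\otimes G^\vee)$ are invariant under $\Pic^0(E)$, so they have rank zero, by comparing determinants. Thus $M$ vanishes over a dense open subset of $E$.

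Consequently HN factors of objects of $D_j$ lie in $D_j$. We show by induction on $j$ that two slicings $\cP,\cP'$ as in the statement agree on $D_j$.

A complex supported at one point and having at least two cohomology sheaves has a nonzero self-map of negative degree. So semistable objects supported at a point are shifted sheaves. Any two nonzero sheaves supported at that point have nonzero maps in both directions, so the semistable ones have the same phase. Thus HN filtrations on $D_0$ are the cohomological filtrations. This proves the first assertion and the case $j=0$.

For $M\in D_j$ and $x\in E$ put $M_x=M\otimes q_j^*\delta_x\in D_{j-1}$, where $q_j$ is the $j$-th projection. If $G\in D_{j-1}\cap\cP(\psi)$, then $G_x$ is the cone of an endomorphism of $G$, and so lies in $\cP[\psi,\psi+1]$. We have
$$\Hom(M_x,G)=\Hom(M,G_x[-1]),\qquad\Hom(G,M_x)=\Hom(G_x[-1],M).$$
It follows that $M\in\cP(\phi)$ implies $M_x\in\cP[\phi,\phi+1]$. The same holds for $\cP'$.

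Let $M\in D_j\cap\cP(\phi)$. By induction $M_x\in\cP'[\phi,\phi+1]$ for all $x$. Let $M'\to M\to M''$ be the triangle in which $M'$ is the first HN factor for $\cP'$, of phase $\phi'$. Choose $x$ with $M'_x\ne0$. Since $M'_x\in\cP'(\ge\phi')$ and $M''_x[-1]\in\cP'(<\phi')$, the map $M'_x\to M_x$ is nonzero. Hence $\phi'\le\phi+1$. Together with the dual argument this gives $\cP(\phi)\subset\cP'[\phi-1,\phi+1]$ on $D_j$. The same is true with $\cP$ and $\cP'$ exchanged.

Suppose $\phi'>\phi$. Then $M''[-1]$ and $M$ lie in $\cP(<\phi')$, so $M'\in\cP[\phi'-1,\phi')$. This is impossible, because $Z(M')\in\R_{>0}e^{i\pi\phi'}$. Dually, the last HN factor of $M$ for $\cP'$ has phase at least $\phi$. So $M\in\cP'(\phi)$.
\end{proof}

\subsection{Products}
Let $\sigma=(Z,\cP)$ be good on $Y=E^N$, with skyscrapers of phase $0$. Fix $z=i\nu\in\sqrt{-7}\cdot\Q_{>0}$. Call a phase $\psi$ \emph{rational} if $e^{i\pi\psi}\in\R\cdot\KK$. For such $\psi$ put $\cA=\cP(\psi-1,\psi]$ and write $e^{-i\pi\psi}Z=d-ir$ with real $d,r$. On $\cA$ we have $r\ge0$, and $d>0$ on nonzero objects with $r=0$.

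Let $p\colon Y\times E\to Y$ be the projection, and let $M(l)$ denote the twist of $M$ by $\cO_E(l\cdot0)$. Write $Z(p_*M(l))=Z_0(M)+lZ_1(M)$, and define $d_0,d_1,r_0,r_1$ in the same way. We use the following results.

(AP) By \cite{AP,Po07}, the category $\cA_E=\{M\mid p_*M(l)\in\cA\text{ for }l\gg0\}$ is the Noetherian heart of a bounded t-structure on $\Perf(Y\times E)$. It is independent of the choice of an ample line bundle on $E$. The functor $p^*$ and tensor products with vector bundles on $E$ are t-exact. The sequence $0\to\cO\to\cO(l)^{2}\to\cO(2l)\to0$ shows that $p_*$ has amplitude $[0,1]$.

(L) By \cite[Theorem 1.1 and its proof]{Liu}, we have $r_1\ge0$ on $\cA_E$, and $r_0,d_1\ge0$ on objects with $r_1=0$. Consider the slope $\mu=(r_0+\nu d_1)/r_1$, equal to $+\infty$ when $r_1=0$. Let $\mathcal T$ and $\mathcal F$ consist of the objects of $\cA_E$ whose HN slopes are all $>0$ and all $\le0$ respectively. Then the tilt $\langle\mathcal F[1],\mathcal T\rangle$ is the heart $\cP^z(\psi-1,\psi]$ of a stability condition $\sigma^z=(Z_0-zZ_1,\cP^z)$.

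Liu assumes that $r$, $d$ and the parameters are rational, which is achieved here by rescaling $r$ and $d$. He also assumes the support property, and proves it for $\sigma^z$. We will only iterate the construction starting from a point, so this assumption holds.

By (AP), the stability condition $\sigma^z$ is good. If $\delta_y[m]\in\cA$, then $\delta_{(y,x)}[m]\in\mathcal T$, so skyscrapers have phase $0$. By Lemma \ref{lemma_unique}, $\sigma^z$ does not depend on $\psi$. Therefore the description in (L) is valid for every rational $\psi$.

\begin{predl}
\label{prop_functorial}
Let $\sigma,\sigma'$ be as above on $Y,Y'$. Let $\Psi\colon\Perf(Y)\to\Perf(Y')$ be a dg functor such that $\Psi\cP(\phi)\subset\cP'(\phi+\phi_0)$ for all $\phi$, and $Z'\Psi=\kappa Z$ with $\kappa\in\KK^\times$. Then $\Psi\boxtimes\id$ has the same properties with respect to $\sigma^z$ and $\sigma'^z$.
\end{predl}

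\begin{proof}
Write $\Psi$ also for $\Psi\boxtimes\id$. Fix a rational $\psi$, and use $\psi+\phi_0$ on $Y'$. Then $\Psi\colon\cA_E\to\cA'_E$ is exact and multiplies $r_0,r_1,d_0,d_1$ by $|\kappa|$. Rational phases are dense, so it suffices to show that $\Psi$ preserves $\mathcal T$ and $\mathcal F$.

Call $M\in\cA_E$ \emph{torsion-free} if all its nonzero subobjects have $r_1>0$. For $\lambda\in[0,1]$ put $\mu_\lambda=((1-\lambda)r_0+\lambda d_1)/r_1$. These slopes admit HN filtrations, since $\cA_E$ is Noetherian. For a torsion-free $M\neq0$ let $\mu^+_\lambda(M)<\infty$ be the maximal slope of a subobject. It is a supremum of affine functions of $\lambda$, hence convex and continuous. It is enough to prove that $\Psi M$ is torsion-free and that
\begin{equation}
\label{eq_mu}
\mu^+_\lambda(\Psi M)\le\mu^+_\lambda(M)\qquad\text{for all }\lambda.
\end{equation}
Indeed, $\Psi$ then preserves $\mu$-semistability. Let $N\subset\Psi M$ be a nonzero subobject.

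\emph{The case $\lambda=0$.} Take a rational number $c>\mu_0^+(M)$ and a semistable bundle $U$ on $E$ of slope $-c$. Suppose $G=H^0_{\cA}(p_*(M\otimes U))\ne0$. Then the image $Q$ of the adjoint map $G\boxtimes U^\vee\to M$ is nonzero. Let $U'$ be semistable of slope $c'>-c$. The object $H^1_{\cA}(p_*(Q\otimes U'))$ is a quotient of $G\otimes H^1(U^\vee\otimes U')=0$. Hence $r_0(Q)+c'r_1(Q)\ge0$. Letting $c'$ tend to $-c$ we get $\mu_0(Q)\ge c$, a contradiction.

So $G=0$. Then $H^0_{\cA'}(p_*(N\otimes U))\subset\Psi G$ vanishes, and $r_0(N)\le c\,r_1(N)$.

\emph{The case $\lambda=1$.} Put $c=\mu_1^+(M)$ and take $l\gg0$. Suppose $p_*M(l)$ has a semistable subobject $G$ with $d(G)>c\,r(G)$. Let $Q\ne0$ be the image of $G\boxtimes\cO(-l)\to M$. For $m\gg0$ the object $p_*Q(m)$ is a quotient of a sum of copies of $G$. As $r_1(Q)>0$, this gives $r(G)>0$ and $\mu_1(Q)\ge d(G)/r(G)>c$, a contradiction.

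So all HN factors of $p_*M(l)$ satisfy $d\le cr$, and the same holds for $\Psi p_*M(l)$. Thus $d\le cr$ on the subobject $p_*N(l)$. In particular $r(p_*N(l))>0$. If $r_1(N)=0$, this contradicts the inequality $r_0(N)\le0$ from the first case. Hence $\Psi M$ is torsion-free. Letting $l\to\infty$ we get $\mu_1(N)\le c$.

\emph{The general case.} We use induction on $r_1(M)$. The values of $\lambda$ for which $M$ is $\mu_\lambda$-semistable form a closed interval $J$, possibly empty. For $\lambda\notin J$ we get \eqref{eq_mu} by applying the induction hypothesis to the HN factors of $M$. By continuity and the two cases above, \eqref{eq_mu} holds at the endpoints of $J$. On $J$ its right side is affine and its left side is convex, so it holds on $J$.
\end{proof}

Starting from a point, we obtain for $\mathbf z=(z_1,\ldots,z_N)$ a good stability condition $\sigma_{\mathbf z}$ on $E^N$. Its central charge is $\int e^{-\sum z_jp_j}\ch(-)$, where $p_j$ is the class of a point on the $j$-th factor.

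\begin{corollary}
\label{cor_box}
If $M\in\cP_{\mathbf z}(\phi)$ and $M'\in\cP_{\mathbf z'}(\phi')$, then $M\boxtimes M'\in\cP_{(\mathbf z,\mathbf z')}(\phi+\phi')$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop_functorial} repeatedly, starting with the functor $M\otimes(-)$ from $\Perf(\k)$.
\end{proof}

\subsection{The stability condition on $H$}
We compute in $\ell$-adic cohomology with coefficients in $\bar\Q_\ell\supset\KK$. Choose a basis $x,\bar x$ of $H^1(E)$ on which $a^*$ has eigenvalues $a,\bar a$, normalized by $\int x\bar x=1$. On powers of $H$ we name these classes after the corresponding variables. Put
$$(x|y)=\sum x_i\bar y_i,\qquad[x,y]=(\omega x|y).$$
Then $c_1\langle x,y\rangle=(x|y)+(y|x)$ and $(ux|y)=(x|u^\dagger y)$. Therefore
$$c_1\,b(x,y)=a[x,y]-\bar a[y,x].$$
Define two conjugate classes with coefficients in $\KK$:
$$\eta(x)=-a[x,x]=\tfrac{7-\sqrt{-7}}2(hx|x),\qquad\bar\eta(x)=\bar a[x,x]=\tfrac{7+\sqrt{-7}}2(hx|x).$$
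On $H$ put $Z=\int e^{\eta(x)}\ch(-)$. On $H^2$ put
$$Z_2=\int e^{\eta(x)+\eta(y)}\ch(-),\qquad Z^\natural=\int e^{\eta(x)+\bar\eta(y)}\ch(-).$$
All three take values in $\KK$, and $Z^\natural(M\boxtimes N)=Z(M)\overline{Z(N)}$.

\begin{predl}
\label{prop_H}
There are good stability conditions $(Z,\cP)$ on $H$ and $(Z_2,\cP_2)$ on $H^2$, with skyscrapers of phase $0$, such that:
\begin{enumerate}
\item $\cP(\phi)\boxtimes\cP(\phi')\subset\cP_2(\phi+\phi')$;
\item $\Phi$ preserves $(Z,\cP)$ and $\tau$ preserves $(Z_2,\cP_2)$;
\item $Z^\natural(\tau(M\boxtimes N))=0$ for all $M,N\in\Perf(H)$.
\end{enumerate}
\end{predl}

\begin{proof}
(1) Since $h$ is positive definite, there is an isogeny $f\in M_n(\oo)$ with $f^\dagger hf=\mathrm{diag}(2m_j)$ for positive integers $m_j$. Then $f^*\eta=c_1(L)-\sum z_jp_j$, where $z_j=m_j\sqrt{-7}$ and $L$ is a line bundle of multidegree $(7m_j)$. Put
$$\cP(\phi)=\{M\mid f^*M\otimes L\in\cP_{\mathbf z}(\phi)\}.$$
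To see that this is a slicing we use \cite[Proposition 2.2.1, Corollary 2.2.2]{Po07}: a stability condition can be pulled back through $g_*$, for a finite flat map $g$, if tensoring with $g_*\cO$ does not decrease phases. The Fourier--Mukai transform turns $f^*$ into $\hat f_*$, and $\hat f_*\cO$ is an iterated extension of line bundles in $\Pic^0$. So the result applies. We get a good stability condition with central charge $\deg f\cdot Z$, which we rescale. Define $\cP_2$ in the same way using $f\times f$. Now (1) follows from Corollary \ref{cor_box}.

(2) By \eqref{eq_comm}, left and right convolutions with skyscrapers generate the group of translations and twists by $\Pic^0$. By Lemma \ref{lemma_reflection}, the functor $\Pi_r*(-)$ normalizes this group. Let us check that it preserves the central charge. Put $d=r^\dagger x$, and extend $\eta$ to $H^m$ by summing over the factors. Then
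$$\eta(x+rv)+c_1\,b(v,v)+c_1\,b(v,d)=\eta(x)-[v,v]-[d,v].$$
The last term involves the classes $\bar v_i$ and no $v_i$, so
$$\int_ve^{-[v,v]-[d,v]}=\int_ve^{-[v,v]}=\det\omega=1.$$
The shift $n/2$ is even. By the Riemann--Roch theorem the central charge is preserved. By Lemma \ref{lemma_unique} the slicing is preserved up to an even shift. This shift is zero because the functor is an involution.

(3) For $r=(1,-1)^T$ the corresponding exponent is
$$\eta(x+v)+\bar\eta(y-v)+c_1\,b(v,v)+c_1\,b(v,x-y)=\eta(x)+\bar\eta(y)-[x,v]-[v,y].$$
The integral $\int_ve^{-[x,v]-[v,y]}$ is a multiple of $x_1\cdots x_n\,\bar y_1\cdots\bar y_n$. So $Z^\natural(\tau(M\boxtimes N))$ is a multiple of the coefficient of $\bar x_1\cdots\bar x_n$ in $\ch_{n/2}(M)$.

By specialization, $\ch_{n/2}(M)$ is the class of a cycle defined over some finite field $\F_{2^e}$. The $e$-th power of Frobenius multiplies it by $2^{en/2}=(a\bar a)^{en/2}$, while it multiplies $\bar x_1\cdots\bar x_n$ by $\bar a^{en}$. Since $\bar a/a$ is not a root of unity, the coefficient is zero.
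\end{proof}

\section{Rouquier dimension and diagonal dimension}
\label{section_dimensions}

In the first two subsections $\k$ is still algebraically closed of characteristic $2$.

\subsection{Periodic complexes}
Let $Y$ be $H$ or $H^2$, with the slicing of Proposition \ref{prop_H} and the trivial action of $\Gamma$. Testing against skyscrapers shows that objects of $\cP(0,1]$ have cohomology sheaves in a fixed finite range of degrees. So the t-structures defined by the slicing lie at a bounded distance from the standard one.

Consequently, a bounded below complex $U$ with coherent cohomology has an HN filtration, possibly infinite, with phases tending to $-\infty$. Here $\gr_\phi U$ is the stable value of $\gr_\phi$ on the standard truncations of $U$. The complex $U$ is bounded if and only if $\gr_\phi U=0$ for $\phi\ll0$. A morphism with bounded cone induces isomorphisms on $\gr_\phi$ for $\phi\ll0$.

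For $Q\in\Perf(Y)^\Gamma$, the homotopy fixed points $Q^{h\Gamma}$ form such a complex. Put $Q_\phi=\gr_\phi Q^{h\Gamma}$. By \eqref{eq_t}, the map $t\colon Q_\phi[-1]\to Q_{\phi-1}$ is an isomorphism for $\phi\ll0$. Let $\Z[\xi^\R]$ be the group ring of $\R$. Then the element
$$q(Q)=\sum_{c<\phi\le c+1}[Q_\phi]\,\xi^\phi\ \in\ K_0(Y)\otimes\Z[\xi^\R]/(\xi+1)$$
does not depend on $c\ll0$. Induced objects have bounded homotopy fixed points, so $q(Q)$ depends only on the class of $Q$ in $\St(\Perf Y)$.

\begin{lemma}
\label{lemma_kunneth}
For $Q,Q'\in\Perf(H)^\Gamma$ one has $q(Q\boxtimes Q')=q(Q)\boxtimes q(Q')$.
\end{lemma}

\begin{proof}
Put $U=Q^{h\Gamma}\boxtimes Q'^{h\Gamma}=(Q\boxtimes Q')^{h(\Gamma\times\Gamma)}$. The diagonal subgroup of $\Gamma\times\Gamma$ gives a triangle
$$U[-1]\xrightarrow{t_1+t_2}U\to(Q\boxtimes Q')^{h\Gamma}.$$
By Proposition \ref{prop_H}(1), $\gr_\phi U=\bigoplus_\alpha Q_\alpha\boxtimes Q'_{\phi-\alpha}$, a finite sum. Fix $c\ll0$, and then take $\phi\ll c$. Consider the map
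$$t_1+t_2\colon\ \bigoplus_\alpha(Q_\alpha\boxtimes Q'_{\phi+1-\alpha})[-1]\to\bigoplus_\alpha Q_\alpha\boxtimes Q'_{\phi-\alpha}.$$
For $\alpha\le c+1$, the map $t_1$ sends the summand $\alpha$ isomorphically to the summand $\alpha-1$. For $\alpha>c+1$, the map $t_2$ sends the summand $\alpha$ isomorphically to the summand $\alpha$.

Delete from the target the summands with $c<\alpha\le c+1$. The map becomes a sum of two triangular matrices with invertible diagonal entries. So $t_1+t_2$ is split injective on $\gr_\phi$, with cokernel $\bigoplus_{c<\alpha\le c+1}Q_\alpha\boxtimes Q'_{\phi-\alpha}$. These cokernels are semistable, so they are the HN factors of the cone for $\phi\ll0$. It remains to sum over $\phi$ in an interval of length one.
\end{proof}

\begin{predl}
\label{prop_rankone}
Let $Q\in\Perf(H)^\Gamma$. If $\tau(Q\boxtimes Q)\simeq Q\boxtimes Q$ in $\St(\Perf H^2)$, then $Q^{h\Gamma}$ is bounded.
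\end{predl}

\begin{proof}
By Lemma \ref{lemma_kunneth} and Proposition \ref{prop_H}(2), the element $q(Q)\boxtimes q(Q)$ is fixed by $\tau$. Apply $Z^\natural$ and use Proposition \ref{prop_H}(3). We get
\begin{equation}
\label{eq_zero}
\Big(\sum_{c<\phi\le c+1}Z(Q_\phi)\xi^\phi\Big)\Big(\sum_{c<\phi\le c+1}\overline{Z(Q_\phi)}\xi^\phi\Big)=0
\end{equation}
in $\KK[\xi^\R]/(\xi+1)$.

Let $G\subset\R$ be the group generated by $1/2$ and the phases occurring in \eqref{eq_zero}. For every $\phi\in G$ we have $e^{2\pi i\phi}=\kappa/\bar\kappa$ with $\kappa\in\KK^\times$. The only roots of unity in $\KK$ are $\pm1$, so $G\cap\Q=\frac12\Z$. Hence $G\simeq\frac12\Z\oplus\Z^m$ for some $m$. The subring $\KK[\xi^G]/(\xi+1)$ is therefore a Laurent polynomial ring over $\KK[y]/(y^2+1)$. It is a domain, because $i\notin\KK$.

So one of the factors in \eqref{eq_zero} vanishes. Thus $Z(Q_\phi)=0$, and hence $Q_\phi=0$, for all $\phi\ll0$.
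\end{proof}

\subsection{The involution $-1$}
Let $\Gamma$ act on $E^N$ by $-1$, and let $F_N\subset E^N$ be the set of $\k$-points of order dividing $2$, with the reduced structure.

\begin{lemma}
\label{lemma_local}
Every equivariant autoequivalence of $\Perf(E^N)$ preserves the isomorphism class of $\cO_{F_N}$ in $\St(\Perf E^N)$.
\end{lemma}

\begin{proof}
We show that the stable category is semisimple, and that $\cO_{F_N}$ is the sum of all its simple objects, each taken once.

First let $N=1$, so that $F_1$ consists of two points. Let $\pi\colon E\to\mathbb P^1$ be the quotient map and $I=\cO(-F_1)$. We claim that $\pi_*I$ is locally free over $\cO_{\mathbb P^1}[\Gamma]$. This is clear away from $F_1$. Since $E$ is ordinary, its formal group is multiplicative. So at a point of $F_1$ there is a formal coordinate $y$ with $\gamma(1+y)=(1+y)^{-1}$. Then $y+\gamma y=y^2/(1+y)$ is a uniformizer of the ring of invariants, and $y,\gamma y$ is a basis of the maximal ideal over that ring. This proves the claim.

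As $I^{-1}\simeq I\otimes\pi^*\cO(2)$, the complexes $R\Gamma(I)$ and $R\Gamma(I^{-1})$ are perfect over $\k\Gamma$. So $\cO$ and $I$ are orthogonal in the stable category, and $R\Gamma(\cO)\to R\Gamma(\cO_{F_1})=\k\times\k$ is a stable isomorphism. Hence $\cO$ and $I$ both have stable endomorphism algebra $\k\times\k$. The triangle $I\to\cO\to\cO_{F_1}$ splits, and $\cO_{F_1}$ has stable endomorphism algebra $\k^4$.

By the K\"unneth formula, the stable endomorphism algebra of $\cO_{F_N}$ is a product of $4^N$ copies of $\k$. Since $[1]\simeq\id$, it remains to show that $\cO_{F_N}$ generates the stable category.

Choose a section $g$ of $L=\pi^*\cO(2)$ with $g+\gamma g\ne0$. The map $g+\gamma g\colon L^{-1}\to\cO_E$ factors through an induced object. So $\cO_E$ is stably a summand of a sheaf of finite length. Taking external products and then tensor products, we see that every object on $E^N$ is stably a summand of a complex with finite support. Such complexes are generated by the summands of $\cO_{F_N}$ and by induced objects.
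\end{proof}

\subsection{The main theorem}
Now $\Gamma$ acts on $\Perf(H)$ through $\Phi$.

\begin{predl}
\label{prop_free}
Let $\k$ be algebraically closed of characteristic $2$. For all $X,Y\in\Perf(H)^\Gamma$ the complex $\RHom(X,Y)$ is perfect over $\k\Gamma$.
\end{predl}

\begin{proof}
Passing to $X\oplus Y$, we may assume that $X=Y$. The group $\Gamma$ acts on $\End(\Perf H)$ by conjugation. By \eqref{eq_conj} and Lemma \ref{lemma_actions}, the equivalence $W$ is equivariant for the action of $(-1)\times\id$ on $H\times H$. The functor $P_X=\RHom(X,-)\otimes X$ is an equivariant object of $\End(\Perf H)$. Put $N=W^{-1}(P_X)$.

We have $P_X\boxtimes P_X=P_{X\boxtimes X}$, and $s(X\boxtimes X)\simeq X\boxtimes X$ equivariantly for the diagonal action. Hence $s\circ(P_X\boxtimes P_X)\simeq P_X\boxtimes P_X$ equivariantly. Regard $N\boxtimes N$ as an object on $H^2\times H^2$, where $\Gamma$ acts by $-1$ on the first $H^2$ and trivially on the second. By \eqref{eq_swap} we obtain an equivariant isomorphism
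\begin{equation}
\label{eq_NN}
(\tau\boxtimes\tau s)(N\boxtimes N)\simeq N\boxtimes N.
\end{equation}
By Lemma \ref{lemma_actions}(2), we may take the equivariant structure on $\tau\boxtimes\tau s$ to be the product of one on $\tau$ and the trivial one on $\tau s$.

Define an object of $\Perf(H)^\Gamma$, for the trivial action, by
$$Q=pr_{2*}(N\otimes pr_1^*\cO_{F_n})=\bigoplus_{e\in F_n}N|_{e\times H}.$$
Let $\Theta(M)=pr_{2*}((N\boxtimes N)\otimes pr_1^*M)$ for $M\in\Perf(H^2)$. This is an equivariant functor, and $Q\boxtimes Q=\Theta(\cO_{F_{2n}})$. By \eqref{eq_NN}, $\Theta\simeq\tau s\circ\Theta\circ\tau^T$, where $\tau^T$ is the equivariant autoequivalence given by the transposed kernel of $\tau$. Lemma \ref{lemma_local} now gives stable isomorphisms
$$Q\boxtimes Q\simeq\tau s\,\Theta(\tau^T\cO_{F_{2n}})\simeq\tau s(Q\boxtimes Q)\simeq\tau(Q\boxtimes Q).$$
By Proposition \ref{prop_rankone}, $Q^{h\Gamma}$ is bounded. Hence the derived fibre of $Q$ at $0$ is perfect over $\k\Gamma$, and so is its summand $N|_{(0,0)}$. The dual of this summand is
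$$\RHom(N,\delta_0\boxtimes\delta_0)\simeq\RHom(P_X,\id)\simeq\RHom(X,X).$$
These isomorphisms are equivariant, because $\delta_0\boxtimes\delta_0$ has only one equivariant structure.
\end{proof}

\begin{theorem}
\label{theorem_main}
Let $\k$ be any field of characteristic $2$. Then:
\begin{enumerate}
\item $\Perf(A_\k)=\Perf(H_\k)^\Gamma$, and $\Rdim\Perf(A_\k)\le(n+1)(2n+1)-1$;
\item $A_\k$ is not smooth, that is, $\Ddim\Perf(A_\k)=\infty$;
\item if $\k$ is algebraically closed, then $\Perf(A_\k)$ has a bounded t-structure.
\end{enumerate}
\end{theorem}

For $n=4$ this gives Theorem \ref{theorem_A}.

\begin{proof}
(1) We claim that $t^{n+1}$ vanishes on every $X\in\Perf(H_\k)^\Gamma$. This may be checked over $\bar\k$. There the t-structure with heart $\cP(0,1]$ is $\Gamma$-invariant by Proposition \ref{prop_H}(2). So $X$ has a finite equivariant filtration with quotients $X_i[i]$, where $X_i\in\cP(0,1]$.

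Let $C$ be the complex of filtered endomorphisms of $X$. The unit $\k\to\RHom(X,X)$ factors equivariantly through $C$. The complex $C$ is an iterated extension of the complexes $\RHom(X_i,X_j)[j-i]$ with $j\ge i$. These are perfect over $\k\Gamma$ by Proposition \ref{prop_free}. By Serre duality on $H$ they have no cohomology in degrees above $n$. For a perfect complex, homotopy fixed points and homotopy orbits agree. Therefore $H^{n+1}(\Gamma,C)=0$, which proves the claim.

It follows that $X$ is a summand of the cone of $t^{n+1}$. By \eqref{eq_t}, $X\in\langle\Ind\Res X\rangle_n$. By \cite{Ro}, $\Perf(H_\k)=\langle G\rangle_{2n}$ for some $G$. Thus $X\in\langle\Ind G\rangle_{(n+1)(2n+1)-1}$, and both assertions follow.

(2) We may assume that $\k$ is algebraically closed. Put $R^e=R^{\op}\otimes R$. The algebra $A^{\op}\otimes A=R^e\rtimes(\Gamma\times\Gamma)$ is free of rank $2$ over the subalgebra $R^e\rtimes\Gamma$ given by the diagonal subgroup. As a module over this subalgebra, $A=R\oplus R\gamma$. If $A$ were smooth, then $R$ would be perfect over $R^e\rtimes\Gamma$. This means that the identity functor would vanish in $\St(\End(\Perf H))$. Under $W$ the identity corresponds to $\delta_0\boxtimes\delta_0$. Its complex of global sections is $\k$, which is not perfect over $\k\Gamma$. This is a contradiction.

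(3) The invariant t-structure on $\Perf(H_\k)$ lifts to $\Perf(H_\k)^\Gamma$, which equals $\Perf(A_\k)$ by (1).
\end{proof}

\begin{corollary}
\label{cor_tensor}
The dg algebras $A_\k$ and $A_\k^{\op}$ are regular, but $\Rdim\Perf(A_\k^{\op}\otimes A_\k)=\infty$. Also, $\Perf(A_\k)$ is not a full dg subcategory of $\Perf(B)$ for any smooth and compact $B$.
\end{corollary}

\begin{proof}
Over a regular compact dg algebra, every module with finite-dimensional total cohomology is perfect \cite{BVdB,Or16}. If $A_\k^{\op}\otimes A_\k$ were regular, then $A_\k$ would be smooth. For the same reason, $\Perf(A_\k)$ would be admissible in $\Perf(B)$. It would then be smooth by \cite[Theorem 3.24]{LS}.
\end{proof}

The proof uses characteristic $2$ in an essential way, and the following remains open.

\begin{question}
Is there a regular compact dg algebra that is not smooth over an algebraically closed field of odd characteristic? Over $\C$?
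\end{question}

\section{Topological $K$-theory}
\label{section_lattice}

\subsection{Facts about $K$-theory}
Blanc \cite{Bl} defines natural maps
$$K(B)\to K^{\mathrm{st}}(B)\to\Ktop(B)=K^{\mathrm{st}}(B)[\beta^{-1}]\to HP(B)$$
for dg algebras over $\C$, with $\Ktop(\C)=KU$. By construction they are compatible with external products. We use three more results.

\begin{enumerate}
\item[(K1)] The map $K(B)/q\to K^{\mathrm{st}}(B)/q$ is an equivalence for every $q\ge1$ \cite{AH}.
\item[(K2)] Let $\cC\to\mathcal D$ be an exact functor of Karoubian stable $\infty$-categories whose image generates $\mathcal D$. Suppose $\cC$ has a bounded t-structure, and the functor is fully faithful on the heart, in the sense of mapping spaces. Then $K_j(\cC)\simeq K_j(\mathcal D)$ for $j\ge0$ \cite[Theorem 2.1]{BL}.
\item[(K3)] For a henselian local ring $V$ with residue field $\k$, and $q$ invertible in $\k$, one has $K_j(V;\Z/q)\simeq K_j(\k;\Z/q)$ for $j\ge1$ \cite{Ga}.
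\end{enumerate}

\subsection{The twisted sector}
Let $n=8$, so that $A$ is defined over $\Z_2$. Let $L_0$ be the fraction field of the ring of Witt vectors of $\k=\bar\F_2$. Fix an isomorphism $\bar L_0\simeq\C$ and put $B=A\otimes_{\Z_2}\C$. Since $2$ is invertible in $\C$, the dg algebra $B$ is smooth and compact, and $\Perf(B)=\Perf(H_\C)^\Gamma$.

Let $\chi$ be the involution of $A=R\rtimes\Gamma$ that fixes $R$ and sends $\gamma$ to $-\gamma$. It is the identity modulo $2$. The functor $(M,N)\mapsto M\otimes_AN$ defines pairings between invariants of $A$ and of $A^{\op}$, and between those of their base changes. We denote them by $(-,-)$. They satisfy $(\chi x,\chi y)=(x,y)$.

\begin{lemma}
\label{lemma_HP}
There are $x\in HP_*(B)$ and $y\in HP_*(B^{\op})$ with $(x-\chi x,y)\ne0$.
\end{lemma}

\begin{proof}
The Hochschild homology of $B$ is $HH_*(R_\C)_\Gamma\oplus HH_*(R_\C,R_\C\gamma)_\Gamma$, and $\chi$ acts by $-1$ on the second summand. The element $\gamma$ acts trivially on $HH_*(R_\C,R_\C\gamma)$, see \cite{GJ}. The Serre functor of $\Perf(H)$ is $[n]$, so up to a shift this space is dual to the cohomology of
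$$\RHom(\Phi,\id)\simeq\RHom(\Pi_a\boxtimes\delta_0,\delta_0\boxtimes\delta_0).$$
It is nonzero, because $\Pi_a$ is a shift of a nonzero vector bundle. So $\chi\ne1$ on $HH_*(B)$.

The Hodge-to-de Rham spectral sequence degenerates \cite{Ka}, so $\chi\ne1$ on $HP_*(B)$. The pairing is nondegenerate on Hochschild homology \cite{Sh}, and by the degeneration also on $HP$.
\end{proof}

\begin{predl}
\label{prop_Ktop}
For all $x\in\Ktop_i(B)$ and $y\in\Ktop_j(B^{\op})$ one has $(x-\chi x,y)=0$ in $\pi_{i+j}KU$.
\end{predl}

\begin{proof}
It suffices to prove this modulo $q=5^m$ for every $m$. After multiplying by powers of $\beta$, we may assume that $x,y$ come from $K^{\mathrm{st}}$ and that $i,j\ge2$. By (K1), their reductions modulo $q$ come from algebraic $K$-theory, which commutes with filtered colimits. So they come from classes
$$x_1\in K_i(A_L;\Z/q),\qquad y_1\in K_j(A_L^{\op};\Z/q)$$
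for a finite extension $L$ of $L_0$. We must show that $(x_1-\chi x_1,y_1)=0$.

Let $V$ be the ring of integers of $L$. Its residue field is $\k$. There is a localization sequence
$$\cN\to\Perf(A_V)\to\Perf(A_L),$$
where $\cN$ is generated by the image of the restriction of scalars $\iota_*\colon\Perf(A_\k)\to\Perf(A_V)$.

By Theorem \ref{theorem_main}(3), $\Perf(A_\k)$ has a bounded t-structure. Let $X,Y$ lie in its heart. The triangle $X[1]\to\iota^*\iota_*X\to X$ shows that $\Hom(X,Y[l])\simeq\Hom(\iota_*X,\iota_*Y[l])$ for $l\le0$. By (K2), $K_l(A_\k)\simeq K_l(\cN)$ for $l\ge0$.

The involution $\chi$ is the identity on $A_\k$. So it acts trivially on $K_{i-1}(\cN;\Z/q)$, and the boundary of $x_1-\chi x_1$ is zero. Hence $x_1-\chi x_1$ lifts to a class $x'\in K_i(A_V;\Z/q)$. The category $\Perf(A_\k^{\op})=\Perf(A_\k)^{\op}$ also has a bounded t-structure. So in the same way $y_1-\chi y_1$ lifts to a class $y'\in K_j(A_V^{\op};\Z/q)$.

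The class $(x'-\chi x',y')\in K_{i+j}(V;\Z/q)$ restricts to zero over $\k$, where $\chi$ is the identity. By (K3) it is zero. Restricting it to $L$ we get
$$0=\big((1-\chi)^2x_1,(1-\chi)y_1\big)=4\,(x_1-\chi x_1,y_1).$$
Since $q$ is odd, the proposition follows.
\end{proof}

\begin{theorem}
\label{theorem_lattice}
There are a complex abelian variety $H$ of dimension $8$ and an action of $\Z/2$ on $\Perf(H)$ with the following property. The equivariant category is $\Perf(B')$ for a smooth and compact dg algebra $B'$, and the map $\Ktop_*(B')\otimes\C\to HP_*(B')$ is not surjective.
\end{theorem}

\begin{proof}
If the map were surjective for both $B$ and $B^{\op}$, then Proposition \ref{prop_Ktop} would contradict Lemma \ref{lemma_HP}. Let $B'$ be one of these two algebras for which it is not surjective. Since $\Perf(H_\C)^{\op}\simeq\Perf(H_\C)$, in either case $\Perf(B')$ is the equivariant category of an action of $\Gamma$ on $\Perf(H_\C)$.
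\end{proof}

\begin{corollary}
\label{cor_geom}
The equivariant category in Theorem \ref{theorem_lattice} is not quasi-equivalent to an admissible subcategory of $\Perf(Y)$ for any smooth projective complex variety $Y$.
\end{corollary}

\begin{proof}
For $\Perf(Y)$ the Chern character is an isomorphism after tensoring with $\C$, by \cite{Bl}. Both $\Ktop$ and $HP$ are additive for semi-orthogonal decompositions, so the same holds for admissible subcategories.
\end{proof}

\end{document}
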